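\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cc}{{\bf C}}
\newcommand{\rr}{{\bf R}}
\newcommand{\nn}{{\bf N}}
\newcommand{\zz}{{\bf Z}}
\newcommand{\ov}{\overline}
\newcommand{\pd}{\partial}
\newcommand{\var}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\e}{\epsilon}
\newcommand{\cL}{\mathcal}
\newcommand{\fix}{\operatorname{Fix}}

\title[Non-abelian CR singularities]{Convergent normalization at a non-abelian CR singularity of maximum complex tangent space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider real analytic third order perturbations of product quadrics in $\cc^{2p}$. When no eigenvalue has modulus one, we construct a convergent normal form for every such perturbation. This removes both the existence of deck transformations and the abelian condition from a theorem of Gong and Stolovitch. The normal form can be made unique up to a linear map when a twist determinant is non-zero. For $p\geq2$ and any product quadric, hyperbolic components included, we show that all formal equivalences of a perturbation with generic cubic terms converge, with no small divisors condition. Finally, a purely elliptic example shows that genericity cannot be dropped.
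\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
This paper deals with the local holomorphic classification of a real analytic submanifold $M$ of real dimension $2p$ in $\cc^{2p}$, at a point where its tangent space is a complex subspace. For $p=1$ these are the CR singular surfaces of Bishop~\cite{Bi65}. Moser and Webster~\cite{MW83} found a convergent normalization when the Bishop invariant satisfies $0<\gamma<1/2$, and Huang and Yin~\cite{HY09} classified the surfaces with $\gamma=0$. For $\gamma>1/2$, formal equivalence does not imply holomorphic equivalence \cite{MW83,Go04}. Chen~\cite{Ch26} recently proved that the Brjuno condition is sharp for the equivalence with a non-exceptional hyperbolic quadric.

For $p>1$ the theory was developed by Gong and Stolovitch \cite{GS16,GS19}; see also their survey~\cite{GS26}. Their convergent normal form applies to perturbations of product quadrics that satisfy two strong conditions, recalled below. Our main purpose is to remove both. We then study when formal and holomorphic equivalence agree.

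\subsection{Product quadrics and deck transformations}
We use coordinates $(z,w)\in\cc^p\times\cc^p$. Let $j\mapsto j'$ be an involution of $\{1,\dots,p\}$. A {\it product quadric} is given by
\begin{equation}\label{Q}
Q\colon\ w_j=q_j(z,\ov z):=z_j\ov z_{j'}+\gamma_j\ov z_{j'}^2+\ov\gamma_{j'}z_j^2,\qquad 1\leq j\leq p.
\end{equation}
If $j'=j$, the component is {\it elliptic} ($0<\gamma_j<1/2$) or {\it hyperbolic} ($1/2<\gamma_j\leq\infty$), where $\gamma_j=\infty$ means that $q_j=z_j^2+\ov z_j^2$. If $j'\neq j$, the component is {\it complex}, and $\gamma_{j'}=1-\ov\gamma_j$ with $\gamma_j\in\cc\setminus\{0,1/2,1\}$. Up to equivalence, these are the product quadrics of \cite[Section 1.4]{GS16}. The {\it eigenvalues} $\mu_j^{\pm1}$ of $Q$ are defined by
\begin{equation}\label{mu}
\mu_j+2+\mu_j^{-1}=(\gamma_j\ov\gamma_{j'})^{-1},\qquad|\mu_j|\geq1.
\end{equation}
We always have $\mu_j\neq1$. We have $|\mu_j|>1$ exactly for the elliptic components and for the complex ones with $\operatorname{Re}\gamma_j\neq1/2$. A {\it third order perturbation} of $Q$ is a real analytic or formal submanifold
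\[
M\colon\ w=E(z,\ov z)=q(z,\ov z)+O(|z|^3).
\]

The complexification $\cL M$ of $M$ has two projections $\pi_1,\pi_2$ to $\cc^{2p}$, each of degree $2^p$. {\it Condition} D of \cite{GS16} requires that $\pi_1$ have $2^p$ deck transformations. When $p>1$, a cubic perturbation can destroy all the non-trivial ones \cite[Example 2.3]{GS16}. Under condition D, the deck transformations of $\pi_1$ and $\pi_2$ combine into $p$ maps $\sigma_1,\dots,\sigma_p$, and the CR singularity is called {\it abelian} if these commute. Theorem 1.3 of \cite{GS16} states that if $M$ satisfies condition D, is abelian, and has all $|\mu_j|\neq1$, then it is holomorphically equivalent to an explicit $\widehat M$ that depends on $p$ functions of $p$ variables.

Outside the abelian case, \cite{GS19} gives a formal normal form under condition~D together with non-resonance and non-degeneracy conditions. It is built on a Poincar\'e-Dulac normalization, and \cite{GS19} shows that the latter can diverge even for a purely elliptic $M$.

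\subsection{Holomorphic normalization without deck transformations}
In section~\ref{secann} we attach to $M$ three $\cc^p$-valued series
\[
Z=z+O(t),\qquad W=w+O(t),\qquad\mathsf m=\mu+O(t).
\]
They are Taylor series in $z$ and in a scaling parameter $t$, and Laurent series in $w$. Their coefficients are polynomials, computed by a linear recursion, in the Taylor coefficients of $E$ and $\ov E$. Let $\Pi$ be the projection that deletes all monomials having a negative exponent. We say that $M$ is in {\it normal form} if
\begin{equation}\label{nf}
\Pi Z=z,\qquad\Pi W=w.
\end{equation}
Give $z$ weight $1$ and $w$ weight $2$. A formal biholomorphism $G=(G',G'')$ of $\cc^p\times\cc^p$ is {\it unipotent} if $G'-z$ has only terms of weight at least $2$ and $G''-w$ has only terms of weight at least $3$. We call $G''(0,w)$ its {\it initial value}. Our main result is the following.

\begin{thm}\label{main}
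Let $M$ be a formal third order perturbation of a product quadric with $|\mu_j|\neq1$ for all $j$. For each formal map $g(w)=w+O(|w|^2)$ there is a unique unipotent $G$ with initial value $g$ such that $G^{-1}(M)$ is in normal form. If $M$ is real analytic and $g$ converges, then $G$ converges. In particular, every real analytic $M$ of this kind is holomorphically equivalent to a normal form.
\end{thm}

Nothing is assumed on deck transformations, resonances or small divisors. Some functional freedom is unavoidable, because $Q$ has the automorphisms $(z_j,w_j)\mapsto(\beta_j(w)z_j,\beta_j(w)^2w_j)$, where the units $\beta_j$ are subject only to a reality condition.

The manifolds $\widehat M$ belong to a class which we call {\it split} (Definition~\ref{split}), and split manifolds satisfy \eqref{nf}. Thus the normal form of \cite{GS16} is a special case of ours.

\begin{cor}\label{cor}
Let $M,\tilde M$ be real analytic third order perturbations of a product quadric with $|\mu_j|\neq1$ for all $j$.
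\begin{enumerate}
\item[(i)] A formal equivalence $F$ from $M$ to $\tilde M$ converges if and only if $F''(0,w)$ converges.
\item[(ii)] If $M$ is formally equivalent to a split submanifold, then it is holomorphically equivalent to one.
\item[(iii)] If a formal biholomorphism sends $M$ into $\cc^p\times\rr^p$, then so does a convergent one.
\end{enumerate}
\end{cor}

By the formal part of \cite[Section 5]{GS16}, assertion (ii) applies to every abelian CR singularity. Assertion (iii) replaces the abelian hypothesis in the flattening result \cite[Corollary 1.5]{GS16} by a necessary and sufficient one. The restriction on the eigenvalues cannot be omitted: the non-exceptional hyperbolic surfaces constructed in \cite{MW83} are formally flat but not holomorphically flat.

\subsection{A unique normal form}
In section~\ref{sectwist} we define a $p\times p$ {\it twist matrix} $\mathbf T$. Its determinant is a non-zero polynomial in the cubic and quartic coefficients of $E$ and $\ov E$. A normal form is {\it complete} if in addition
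\begin{equation}\label{cnf}
\Pi\,\mathsf m(t,0,w)=\mu+t^2\mathbf Tw.
\end{equation}

\begin{thm}\label{twist}
Let $M,\tilde M$ be as in Corollary~$\ref{cor}$, and suppose that $\det\mathbf T\neq0$ for $M$. There is a unique unipotent formal $G$ such that $G^{-1}(M)$ is in complete normal form, and this $G$ converges. Every formal equivalence from $M$ to $\tilde M$ converges. One exists if and only if $\det\mathbf T\neq0$ for $\tilde M$ too and the two complete normal forms differ by a linear automorphism of $Q$ of the form
\begin{equation}\label{lin}
\tilde z_{\nu(j)}=b_jz_j,\qquad\tilde w_{\nu(j)}=b_j^2w_j,
\end{equation}
where $\nu$ is a permutation and the $w_j$ are scaled as in \eqref{pi} below.
\end{thm}

\subsection{Convergence and divergence of formal equivalences}
Our next result covers all product quadrics. The eigenvalues may have modulus one, and they may be Liouville or roots of unity.

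\begin{thm}\label{generic}
Let $Q$ be any product quadric with $p\geq2$. There is a non-zero polynomial $\Delta$ in the real and imaginary parts of the cubic coefficients of $E$ with the following property. If $M$ is a real analytic third order perturbation of $Q$ with $\Delta\neq0$, then every formal biholomorphism that sends $M$ onto a real analytic submanifold converges.
\end{thm}

So the divergence known for hyperbolic surfaces is exceptional when $p\geq2$. In view of \cite{MW83}, one might hope that no genericity is needed in the elliptic case. This is false.

\begin{thm}\label{div}
Let $Q$ be any product of $p\geq2$ elliptic Bishop quadrics with non-zero Bishop invariants. There are two real analytic third order perturbations of $Q$, both satisfying condition {\rm D}, that are formally but not holomorphically equivalent.
\end{thm}

We point out three limitations. The conditions \eqref{nf} are recursive polynomial conditions on $E$, not a list of vanishing monomials. The initial values in Theorem~\ref{main} form a larger set than those of the automorphisms of $Q$. When some $|\mu_j|=1$, we prove the convergence of equivalences but do not construct a normal form.

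Several ideas come from earlier work. The annuli of section~\ref{secann} are the invariant hyperbolas of \cite{MW83}, that is, the complexified boundaries of Bishop discs in the elliptic case. Here we construct them without deck transformations. Attached discs were used to prove convergence and flattening theorems by Huang and Yin \cite{HY09,HY16}. As in \cite[Lemma 4.3]{GS16}, we keep the unknown map on the right in every composition. Proposition~\ref{rigid} is a several-variable counterpart of the rigidity of groups of one-variable germs (see Cerveau and Moussu \cite{CM88}), and it adapts the Watson and Cauchy-Heine arguments of summability theory. Theorem~\ref{div} combines radial deformations, as in Gong~\cite{Go04}, with a divergent resonant saddle of the kind classified by Martinet and Ramis~\cite{MR83}. Singular differential equations were used to produce divergent CR equivalences by Kossovskiy and Shafikov~\cite{KS16}.

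\subsection{Notation}
Products, quotients and powers of $p$-vectors are taken componentwise. The identity map is $I$. The coefficient of $s^n$ in a Laurent series $u(s)$ is $[u]_n$, and the coefficient of $t^n$ in a series $u$ is $u^{(n)}$. Objects attached to $\tilde M$ carry a tilde.

\section{Complexification and rescaling}\label{secpre}

In this section we fix coordinates on $\cL M$ and record two elementary facts.

\subsection{The two projections}
Replacing $\ov z$ by $z^*$, we take $(z,z^*)$ as coordinates on $\cL M$. The projections are $(z,E(z,z^*))$ and $(z^*,\ov E(z^*,z))$, and $M$ is the image under the first one of the fixed-point set of $\rho(z,z^*)=(\ov{z^*},\ov z)$. Let $d_j=-1/(\gamma_j(1+\mu_j))$, with $d_j=i$ if $\gamma_j=\infty$. Define $x=(x_1,\dots,x_p)$, $x_j=(\xi_j,\eta_j)$, by
\[
z_j=\xi_j+\eta_j,\qquad z^*_{j'}=d_j(\xi_j+\mu_j\eta_j).
\]
Note that $\rho$ sends the $x_j$-plane onto the $x_{j'}$-plane. The complexifications of $q_j$ and $\ov q_{j'}$ coincide, and by \eqref{mu} they are a non-zero multiple of $\xi_j\eta_j$. We multiply each $w_j$ by a constant, and we permute and rescale the components of the second projection. This gives
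\begin{equation}\label{pi}
\pi_1(x)=(\xi+\eta,\ \xi\eta+O(|x|^3)),\qquad\pi_2(x)=(\xi+\mu\eta,\ \xi\eta+O(|x|^3)).
\end{equation}
Let $\pi_1^0,\pi_2^0$ be these maps for $Q$. Their groups of deck transformations are generated by the reflections
\[
T_{1j}\colon x_j\mapsto(\eta_j,\xi_j),\qquad T_{2j}\colon x_j\mapsto(\mu_j\eta_j,\mu_j^{-1}\xi_j),
\]
which leave $x_k$ unchanged for $k\neq j$. The {\it mirrors} are the zero sets of $l_j=\xi_j-\eta_j$ and $n_j=\xi_j-\mu_j\eta_j$. Off the mirrors, both $\pi_i^0$ are local biholomorphisms. The map $S_j=T_{2j}T_{1j}$ sends $x_j$ to $(\mu_j\xi_j,\mu_j^{-1}\eta_j)$.

\subsection{Rescaling}
A formal equivalence $F\colon M\to\tilde M$ between perturbations of $Q$ induces formal biholomorphisms $\Phi$ and $F^*$ such that $\tilde\pi_1\Phi=F\pi_1$ and $\tilde\pi_2\Phi=F^*\pi_2$. Let $\delta_t(z,w)=(tz,t^2w)$ and
\[
\pi_{i,t}(x)=\delta_t^{-1}\pi_i(tx),\qquad F_t=\delta_t^{-1}F\delta_t,\qquad\Phi_t(x)=t^{-1}\Phi(tx).
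\]
These are power series in $t$ with polynomial coefficients; for $F_t$ we use that $F$ preserves the tangent space $w=0$. We have $\pi_{i,0}=\pi_i^0$. Also $F$ is unipotent if and only if $F_0=I$, in which case $\Phi_0=I$.

\begin{lemma}\label{linpart}
If all $|\mu_j|>1$, then $F_0$ is an automorphism of $Q$ of the form \eqref{lin}.
\end{lemma}
\begin{proof}
Setting $t=0$ shows that $F_0$ preserves $Q$ and that the linear map $\Phi_0$ normalizes both groups of deck transformations. So $\Phi_0$ permutes the $T_{1j}$, and also the $T_{2j}$. Since $T_{1j}$ commutes with $T_{2k}$ exactly when $j\neq k$, the two permutations are the same permutation $\nu$. Thus $\Phi_0$ conjugates $S_j$ to $S_{\nu(j)}$, and it matches their expanding eigenlines and their contracting eigenlines. As it also conjugates $T_{1j}$ to $T_{1\nu(j)}$, it is given by $\tilde x_{\nu(j)}=b_jx_j$.
\end{proof}

We will use Bernstein's inequality. If $B$ is a closed ball of radius $b$ in $\cc^n$ and $h$ is a polynomial of degree at most $m$, then
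\begin{equation}\label{bern}
|h(x)|\leq(1+\operatorname{dist}(x,B)/b)^m\sup\nolimits_B|h|.
\end{equation}

\begin{lemma}\label{test}
Let $h\in\cc[[z,w]]$. If the series $h\circ\delta_t$ in $t$ converges uniformly for $(t,z,w)$ near some point $(0,z_0,w_0)$, then $h$ converges. In particular, if $M$ is real analytic and $h\circ\pi_1$ converges, then so does $h$.
\end{lemma}
\begin{proof}
The part of $h$ of weight $m$ has degree at most $m$ and is bounded by $C^{m+1}$ on a ball. By \eqref{bern}, a similar bound holds on the unit polydisc. For the last assertion, invert $\pi_{1,t}$ near a point off the mirrors.
\end{proof}

\section{Invariant annuli}\label{secann}

In sections \ref{secann}--\ref{sectwist} we assume that all $|\mu_j|>1$. We show here that the curves invariant under $T_{1j}$ and $T_{2j}$ persist even when these involutions do not. We then use the curves to define $Z$, $W$ and $\mathsf m$.

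\subsection{Existence and uniqueness}
Fix $j$. Let $a\in\cc^*$, and let $y=(y_k)_{k\neq j}$ satisfy $l_k(y_k)n_k(y_k)\neq0$. On the curve
\[
\var^{(0)}(s)\colon\quad x_j=(as,a/s),\qquad x_k=y_k\quad(k\neq j),
\]
the maps $T_{1j}$ and $T_{2j}$ act by $s\mapsto1/s$ and $s\mapsto\mu_j/s$. By an {\it annulus} we mean a pair of series $\var=\var^{(0)}+\sum_{n\geq1}t^n\var^{(n)}(s)$ and $m=\mu_j+\sum_{n\geq1}t^nm^{(n)}$, where the $\var^{(n)}$ are Laurent polynomials, such that
\begin{equation}\label{ann}
\pi_{1,t}\var(s)=\pi_{1,t}\var(1/s),\qquad\pi_{2,t}\var(s)=\pi_{2,t}\var(m/s).
\end{equation}

\begin{lemma}\label{annuli}
There is a unique annulus whose components satisfy
\begin{equation}\label{par}
[\xi_j]_1=a,\qquad[x_k]_0=y_k\quad(k\neq j).
\end{equation}
Its coefficients are rational in $(a,y)$ and holomorphic on the above parameter set. Every annulus is obtained from it by substituting power series in $t$ for $(a,y)$. If $M$ is real analytic, then $\var$ and $m$ converge for small $t$ and $1/2<|s|<2$, locally uniformly in $(a,y)$.
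\end{lemma}
\begin{proof}
Write $m=\la^2$ and set
\[
O_1^\pm u=u(s)\pm u(1/s),\qquad O_2^\pm u=u(\la s)\pm u(\la/s).
\]
Then \eqref{ann} reads $O_i^-(\pi_{i,t}\var)=0$ for $i=1,2$. Let $\cL W$ be the Banach algebra of Laurent series with the norm $\sum|[u]_n|2^{|n|}$, and let $\cL W^\pm$ be the subspaces on which $u(1/s)=\pm u(s)$. Let $\cL W_\la$ consist of the $u$ for which $u(s)$ and $u(\la s)$ are both in $\cL W$.

Split $h\in\cL W^{2p}$ as $h_-+h_+$, where $h_+$ collects the positive powers of $s$, and seek $\var$ in the form $h_-(s)+h_+(s/\la)$. For $|\la|>1$ this identifies $\cL W$ with $\cL W_\la$. Moreover, $\var(s)$ and $\var(\la s)=h_-(\la s)+h_+(s)$ depend holomorphically on $(h,\la)$ as elements of $\cL W^{2p}$. For a real analytic $M$ and small $t$, \eqref{ann}--\eqref{par} is therefore a holomorphic equation in $(h,\la)$ with parameters $(t,a,y)$. We claim that its linearization at $t=0$, $\var=\var^{(0)}$, $\la^2=\mu_j$ is invertible. We express it in terms of $\dot\la$ and the total variation $\dot\var\in\cL W_\la^{2p}$.

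For $n\geq1$, the coefficients of $s^n$ in $O_1^\pm u$ and $O_2^\pm u$ are obtained from $\la^n[u]_n$ and $[u]_{-n}$ by the matrix
\[
\begin{pmatrix}\la^{-n}&\pm1\\1&\pm\la^{-n}\end{pmatrix},
\]
whose inverse is bounded uniformly in $n$. Hence we have isomorphisms
\begin{align}
\cL W_\la\ni u&\mapsto(O_1^-u,\ O_2^-u,\ [u]_0)\in(\cL W^-)^2\times\cc,\label{iso-}\\
\cL W_\la\times\cc\ni(u,c)&\mapsto(O_1^+u,\ O_2^+u+c)\in(\cL W^+)^2.\label{iso+}
\end{align}
The linearization splits according to the index $k$. For $k\neq j$ it is invertible by \eqref{iso-}, since $y_k$ is off the mirrors. For $k=j$, write $\dot\xi_j=as(\chi+\psi)$ and $\dot\eta_j=(a/s)(\chi-\psi)$. The two $w_j$-equations, the two $z_j$-equations and \eqref{par} have the linear parts
\begin{equation}\label{linz}
\begin{gathered}
2a^2O_1^-\chi,\qquad2a^2O_2^-\chi,\\
a\{(s+1/s)O_1^-\chi+(s-1/s)O_1^+\psi\},\\
a\la\{(s+1/s)O_2^-\chi+(s-1/s)(O_2^+\psi+2\dot\la/\la)\},\qquad a[\chi+\psi]_0.
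\end{gathered}
\end{equation}
The first line determines $\chi$ up to a constant. Multiplication by $s-1/s$ is an isomorphism from $\cL W^+$ onto $\cL W^-$, because $(s^n-s^{-n})/(s-1/s)$ has norm at most $2^{n+1}$. So by \eqref{iso+} the $z_j$-equations determine $\psi$ and $\dot\la$. The last expression then determines $[\chi]_0$. This proves the claim.

The inverse is rational in $(a,y)$ and preserves Laurent polynomials. Thus for any formal $M$ the equations can be solved uniquely, order by order in $t$, even when the right-hand sides of \eqref{par} are power series in $t$. This proves the formal assertions. The convergence follows from the implicit function theorem.
\end{proof}

\subsection{Basic invariants}
Let $\cL K$ be the set of points $(\xi,\eta)=(ir,-ir)$ with $r\in(\cc^*)^p$. It meets no mirror. The equation $\pi_{1,t}(x)=(z,r^2)$ therefore has a unique solution $x(t,z,r)$ with $x(0,0,r)=(ir,-ir)$, and we use $(z,r)$ as coordinates along $\cL K$. Let $\widehat{\cL A}$ be the ring of formal power series in $(t,z)$ with coefficients holomorphic in $r\in(\cc^*)^p$. Let $\cL A$ be the subring of series that converge near each point $(0,0,r)$. An element that is even in each $r_k$ is regarded as a Laurent series in $w=r^2$.

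At $t=0$, the map $(s,a,y)\mapsto\var(s)$ is a local biholomorphism, and it reaches the points of $\cL K$ at $s=i$, $a=r_j$. Inverting the map, we turn $s$ and $m$ into elements $s_j,m_j$ of $\widehat{\cL A}$, and $\pd/\pd s$ into a vector field $X_j$ in the variables $(z,r)$. Set
\[
c_j=s_j+s_j^{-1},\qquad V_j=(1-s_j^{-2})^{-1}X_j.
\]
At $t=0$ we have $c_j=z_j/r_j$ and $V_j=r_j\pd/\pd z_j$. Now let $\e\in\{\pm1\}^p$ act by $(z,r)\mapsto(z,\e r)$. We average over the sheets of $\pi_1$:
\[
\mathsf c_j=2^{-p}\sum_\e\e_j\,\e^*c_j,\qquad
\mathsf V_j=2^{-p}\sum_\e\e_j\,\e^*V_j,\qquad
\mathsf m_j=2^{-p}\sum_\e\e^*m_j.
\]
This does not change the values at $t=0$. For a real analytic $M$, all these objects have coefficients in $\cL A$. Give $r$ weight $1$ and $t$ weight $-1$. Since $\pi_{i,t}(bx)=\delta_b\pi_{i,bt}(x)$, the uniqueness in Lemma~\ref{annuli} shows that all these objects have weight $0$.

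\begin{lemma}\label{nat}
Let $F\colon M\to\tilde M$ be a formal equivalence, let $\nu$ be as in Lemma~$\ref{linpart}$, and let $\hat F_t$ be $\Phi_t$ written in the coordinates $(z,r)$. Then $\hat F_t$ carries $s_j,m_j,X_j,\mathsf c_j,\mathsf V_j,\mathsf m_j$ to the corresponding objects of $\tilde M$ with index $\nu(j)$.
\end{lemma}
\begin{proof}
If $(\var,m)$ is an annulus of $M$ with index $j$, then $(\Phi_t\var,m)$ is an annulus of $\tilde M$ with index $\nu(j)$. By Lemma~\ref{annuli}, $\Phi_t$ thus preserves $s$ and $m$, and it changes $(a,y)$ independently of $s$. Finally, $\hat F_t$ is a lift of $F_t$ under $w=r^2$, so it intertwines the sign changes.
\end{proof}

\subsection{The series $Z$ and $W$}
We set $Z=r\mathsf c$. It is even in each $r_k$, it has weight $1$, and $Z=z+O(t)$.

An {\it axis} is a formal map $\theta(w)=(O(|w|),\,w+O(|w|^2))$ into $\cc^{2p}$. Its rescaling $\theta_t(w)=\delta_t^{-1}\theta(t^2w)=(0,w)+O(t)$ lifts to $\hat\theta_t(r)=(0,r)+O(t)$. For $v\in\cc^p$ near $0$, let
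\[
\Psi_\theta(v,r)=\exp\Bigl(\sum v_j\mathsf V_j\Bigr)(\hat\theta_t(r)),
\]
where $\exp$ is the time-one flow, understood as a power series in $(t,v)$. At $t=0$ we have $\Psi_\theta=(vr,r)$. So $\Psi_\theta$ is invertible, and we define $W_\theta\in\widehat{\cL A}^p$ by $W_\theta\circ\Psi_\theta=r^2$. Since $\e\Psi_\theta(v,r)=\Psi_\theta(\e v,\e r)$, the series $W_\theta$ is even in each $r_k$. It has weight $2$, and
\begin{equation}\label{Wth}
W_\theta=w+O(t),\qquad W_\theta\circ\theta_t=w.
\end{equation}
If $M$ and $\theta$ are analytic, then $W_\theta\in\cL A^p$. We write $\Psi$ and $W$ when $\theta(w)=(0,w)$. This completes the definition of the normal form \eqref{nf}.

\subsection{Split submanifolds}
\begin{defn}\label{split}
We say that $M$ is {\it split} if, after a change of the coordinates $x$ tangent to the identity, $\pi_1=\pi_1^0$ and
\[
\pi_2=\bigl(\alpha(w)(\xi+m(w)\eta),\ \kappa(w)w\bigr),\qquad w=\xi\eta,
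\]
for some $p$-vectors of power series $\alpha,m,\kappa$.
\end{defn}

In such coordinates $\var^{(0)}$ solves \eqref{ann}, with $m_j(t^2w)$ in place of $m$. Therefore $c_j=z_j/r_j$ and $V_j=r_j\pd/\pd z_j$. Hence $Z=z$ and $W=w$, and a split $M$ is in normal form. The class of split submanifolds is preserved by the automorphisms \eqref{lin}. It is also preserved by the maps
\[
\Lambda_\beta(z,w)=(\beta(w)z,\beta(w)^2w),\qquad\beta_j(0)=1,
\]
as one sees by multiplying $x_j$ by $\beta_j(\xi\eta)$.

In the proof of \cite[Theorem 5.4]{GS16}, the manifold $\widehat M$ is given by $z_j=\xi_j+\Lambda_{1j}(\xi\eta)\eta_j$ and $w_j=\Lambda_{1j}(\xi\eta)\xi_j\eta_j$, with a $\rho$ that permutes and conjugates the coordinates. Taking $\Lambda_{1j}\eta_j$ as a new coordinate shows that $\widehat M$ is split, up to constant factors and the labelling of the coordinates.

\section{Convergence of the normalization}\label{secconv}

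By Lemma~\ref{nat}, the conditions \eqref{nf} become equations in which the unknown map is substituted into known functions. The series $W_\theta$ depends on the axis, so we determine the axis first.

\subsection{Proof of Theorem~\ref{main}}
Let $G$ be unipotent, $N=G^{-1}(M)$ and $\theta=G(0,\cdot)$. By Lemma~\ref{nat}, the objects of $N$ satisfy $\mathsf c^N=\mathsf c\circ\hat G_t$ and $\hat G_t\circ\Psi^N=\Psi_\theta$. So $N$ is in normal form if and only if
\begin{equation}\label{eqG}
\Pi\bigl\{(w/G_t'')^{1/2}\,Z\circ G_t\bigr\}=z,\qquad\Pi\{W_\theta\circ G_t\}=w.
\end{equation}
Here the square root equals $1$ at $t=0$.

Write $\theta_t=(f_t,g_t)$, where $g_t(w)=t^{-2}g(t^2w)$ is given. On $z=0$, the second equation in \eqref{eqG} holds by \eqref{Wth}, and the first one reads
\begin{equation}\label{eqf}
\Pi\bigl\{(w/g_t)^{1/2}Z(t,f_t,g_t)\bigr\}=0.
\end{equation}
At $t=0$ this is the equation $f_0=0$, and its derivative in the unknown is the identity. The terms of order $t^n$ give $f^{(n)}$ as the projection under $\Pi$ of a known series of weight $n+1$. This projection is a weighted homogeneous polynomial. So \eqref{eqf} determines a unique axis $\theta$.

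Now $W_\theta$ is known. Write $G_t=\theta_t+H_t$ with $H_t(0,w)=0$. For every such $H_t$, the two sides of \eqref{eqG} agree on $z=0$. At $t=0$, the equations are solved by $H_0=(z,0)$, and their derivative in $H$ is
\begin{equation}\label{linH}
(\dot H',\dot H'')\mapsto\bigl(\dot H'-\Pi\{z\dot H''/(2w)\},\ \dot H''\bigr).
\end{equation}
This map is invertible on pairs that vanish on $z=0$, and it preserves pairs of weights $(n+1,n+2)$. So the $H^{(n)}$ are determined uniquely, and they are weighted homogeneous polynomials of these weights. This proves the formal assertion.

Suppose that $M$ and $g$ are analytic. Let $\cL B$ be the Banach algebra of series
\[
u=\sum_{J\in\nn^p,\ L\in\zz^p}u_{JL}z^Jw^L,\qquad\|u\|=\sum|u_{JL}|\,b^{|J|}<\infty,
\]
where $b>0$ is small. The projection $\Pi$ has norm one on $\cL B$. Let $u\in\cL A$ be even in each $r_k$. By compactness of the torus, if $b$ is small enough, then $u$ is holomorphic near the set where $|t|\leq b$, $|z_k|\leq2b$ and $e^{-b}\leq|w_k|\leq e^b$. Its expansion can then be evaluated at any $U=(U',U'')\in\cL B^{2p}$ with $\|U'_k\|<2b$ and $\|(U_k'')^{\pm1}\|<e^b$. Thus $(t,U)\mapsto u(t,U)\in\cL B$ is holomorphic near $(0,(z,w))$ and near $(0,(0,w))$.

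We apply the implicit function theorem to \eqref{eqf}, in the subspace of $(\Pi\cL B)^p$ of series independent of $z$. The solution is holomorphic in $t$, and its Taylor coefficients satisfy the above recursion. So $\theta$ converges by Lemma~\ref{test}, and $W_\theta\in\cL A^p$. We decrease $b$ if necessary and apply the implicit function theorem to \eqref{eqG}, in the subspace of $(\Pi\cL B)^{2p}$ of series vanishing on $z=0$. On this space \eqref{linH} has a bounded inverse. Hence $G$ converges. \qed

\subsection{Proof of Corollary~\ref{cor}}
(i) Suppose that $F''(0,w)$ converges. By Lemma~\ref{linpart} we may assume that $F$ is unipotent. Restrict the identity $\tilde{\mathsf c}\circ\hat F_t=\mathsf c$ to $z=0$. Since $\tilde{\mathsf c}=z/r+O(t)$, the implicit function theorem gives $F_t'(0,r^2)\in\cL A^p$. So the axis $\theta=F(0,\cdot)$ converges. Then $\hat F_t=\tilde\Psi_\theta\circ\Psi^{-1}$ has its components in $\cL A$, and $F$ converges by Lemma~\ref{test}.

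(ii) By Lemma~\ref{linpart}, there is a unipotent formal $G$ such that $G^{-1}(M)$ is split. Let $g$ be its initial value, and write $G^{-1}=(\mathsf z,\mathsf w)$. By Lemma~\ref{nat}, $\mathsf c=(\mathsf z/\sqrt{\mathsf w})\circ\delta_t$. The formal submanifold $\mathsf z=0$ is a graph $z=\phi(w)$. Its rescaling is defined by $\mathsf c=0$, so $\phi$ converges. Set
\[
h_j(w)=\bigl(\mathsf w_j\,(\pd\mathsf z_j/\pd z_j)^{-2}\bigr)(\phi(w),w).
\]
Then $t^{-2}h_j(t^2w)$ is the restriction of $(\pd\mathsf c_j/\pd z_j)^{-2}$ to $\mathsf c=0$, so $h$ converges. Now $h_j\circ g$ is $w_j$ times a unit with constant term $1$. Therefore $g^{-1}\circ h^{-1}(w)=\beta(w)^2w$ for some $\beta$ with $\beta_j(0)=1$. The map $G\circ\Lambda_\beta$ pulls $M$ back to a split submanifold, and its initial value is $h^{-1}$. It converges by Theorem~\ref{main}.

(iii) Let $u=(u_1,\dots,u_p)$ be formal holomorphic functions that vanish at $0$, have independent differentials, and are real on $M$. Then $du$ vanishes on the complex space $T_0M$, so $g=u(0,\cdot)$ is invertible. Since $u$ is real on $M$, the map $u\circ\pi_1$ also factors through $\pi_2$. On an annulus, $U(s)=u\pi_1(t\var(s))$ thus satisfies $U(s)=U(1/s)=U(m/s)$. This gives $(m^n-1)[U]_n=0$, so $U$ does not depend on $s$. Hence $u\circ\delta_t$ is annihilated by the $V_j$. Being even in each $r_k$, it is annihilated by the $\mathsf V_j$ too. It follows that $u\circ\delta_t=g(t^2W)$, and $u^0=g^{-1}\circ u$ converges by Lemma~\ref{test}.

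On $M$ we have $\ov{u^0}=\kappa(u^0)$, where $\kappa=\ov g^{-1}\circ g$. So $\kappa\circ u^0\circ\pi_1$ converges. By Lemma~\ref{test} and $u^0(0,w)=w$, the map $\kappa$ converges. In the holomorphic coordinates $(z,u^0)$, the manifold $M$ lies in the product of $\cc^p$ with the fixed-point set of the anti-holomorphic involution $w\mapsto\ov{\kappa(w)}$. That set is holomorphically equivalent to $\rr^p$. \qed

\section{The twist matrix and a unique normal form}\label{sectwist}

In this section we use $\mathsf m$ to select the axis. For this we need to know that the first terms of $Z$ and $\mathsf m$ have no poles in $w$.

\subsection{The twist matrix}
\begin{lemma}\label{nopole}
There are constant $p\times p$ matrices $\mathbf A,\mathbf B,\mathbf D$ such that
\begin{align*}
Z&=z+t(\mathbf Bw+O(z))+O(t^2),\\
\mathsf m&=\mu+t\mathbf Az+t^2(\mathbf Dw+O(z))+O(t^3).
\end{align*}
\end{lemma}
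\begin{proof}
Only a finite jet of $M$ is involved, so we may assume that $M$ is analytic. Fix $j$. Divide the $z_j$-equations in \eqref{ann} by $a$ and the $w_j$-equations by $a^2$. By \eqref{linz}, the linear operator that acts on $(x_j^{(n)}/a,m^{(n)})$ is then independent of $(a,y)$.

Consider the terms of order $t$. On $\var^{(0)}$, the cubic part of the $w_j$-component of $\pi_1$ or $\pi_2$ has the form $\sum_{d=0}^3a^de_d(s,y)$. The term $e_0$ does not depend on $s$, and it drops out. The term $e_1$ is a combination of $s$ and $1/s$, and it is compensated by an $x_j^{(1)}$ that is constant in $s$. Indeed, such a constant adds $a(\eta_j^{(1)}s+\xi_j^{(1)}/s)$ to $w_j$, and the two equations prescribe $\eta_j^{(1)}-\xi_j^{(1)}$ and $\mu_j\eta_j^{(1)}-\xi_j^{(1)}$. It follows that $x_j^{(1)}$ is a quadratic form in $(a,y)$ that does not depend on $s$ when $a=0$, and that $m^{(1)}$ is a linear form in $(a,y)$. By uniqueness, changing $a$ to $-a$ amounts to changing $s$ to $-s$. So $m$ is even in $a$, and $m^{(1)}=\ell(y)$. For $k\neq j$ and $y_k=(ir_k,-ir_k)$, both $l_k$ and $n_k$ are multiples of $r_k$. So $x_k^{(1)}$ is $a/r_k$ times a polynomial in $(a,y)$.

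Consider next the terms of order $t^2$, with all $y_k=(ir_k,-ir_k)$. The known terms in the $z_j$-equations are polynomials in $(a,y)$. Those in the $w_j$-equations are polynomials, except for the terms that are linear in the $x_k^{(1)}$, $k\neq j$. They vanish at $a=0$, because $\var^{(0)}$ and $\var^{(1)}$ are then constant in $s$. After the division by $a$ and $a^2$, we find that $m^{(2)}$ is a Laurent polynomial in $a$ and the $r_k$ with all exponents at least $-1$.

We have $y_k=x_k-tx_k^{(1)}+O(t^2)$. So, as a function of $x$,
\[
m_j=\mu_j+t\ell(x)+t^2\{m^{(2)}-\ell(\var^{(1)})\}+O(t^3).
\]
On $\cL K$, the expression in braces is a Laurent polynomial in $r$, homogeneous of degree $2$, with all exponents at least $-1$. Its average over the signs is therefore linear in $w$. The average of $t\ell(x(t,z,\e r))$ is $2^{-p}h(tz,t^2w)$, where $h$ is the sum of $\ell$ over the fibers of the finite map $\pi_1$. The germ $h$ is holomorphic and vanishes at $0$. This proves the formula for $\mathsf m$.

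Finally, $z_j=ac_j+t(\xi_j^{(1)}+\eta_j^{(1)})+O(t^2)$. On $z=0$, the coefficient of $t$ in $r_jc_j$ is thus a quadratic form in $r$. Its average is linear in $w$.
\end{proof}

We define $\mathbf T=\mathbf D-\mathbf A\mathbf B$. Equivalently, $\mathsf m=\mu+t^2\mathbf Tw+O(t^3)$ on the submanifold $\mathsf c=0$. By Lemma~\ref{nat}, $\mathbf T$ is unchanged by unipotent equivalences, and the condition $\det\mathbf T\neq0$ is preserved by all formal equivalences. The entries of $\mathbf T$ are polynomials in the cubic and quartic coefficients of $E$ and $\ov E$.

To see that $\det\mathbf T$ is not the zero polynomial, take $w_j=q_j/(1-z_j^2-\ov z_{j'}^2)$ in the coordinates of \eqref{Q}. This is the equation \eqref{Q} with $\gamma_j+w_j$ and $\ov\gamma_{j'}+w_j$ in place of $\gamma_j$ and $\ov\gamma_{j'}$, and $\ov w_{j'}=w_j$ on this manifold. The annuli are the conics on which $w_j$ and the $x_k$, $k\neq j$, are constant, and $m_j$ is given by \eqref{mu} with the same substitution. Since $\gamma_j+\ov\gamma_{j'}\neq0$, the matrix $\mathbf T$ is diagonal and invertible.

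\subsection{Proof of Theorem~\ref{twist}}
Write the rescaled axis of $G$ as $\theta_t=(tf,g)$, where now both $f$ and $g$ are unknown series in $(t,w)$. By Lemma~\ref{nat}, equation \eqref{eqf} and condition \eqref{cnf} for $G^{-1}(M)$ read
\[
t^{-1}\Pi\bigl\{(w/g)^{1/2}Z(t,tf,g)\bigr\}=0,\qquad t^{-2}\Pi\{\mathsf m(t,tf,g)-\mu\}=\mathbf Tw.
\]
By Lemma~\ref{nopole}, the left-hand sides are holomorphic at $t=0$, where the equations become
\[
\Pi\{(w/g)^{1/2}(f+\mathbf Bg)\}=0,\qquad\mathbf Af+\mathbf Dg=\mathbf Tw.
\]
Unipotence forces $g=w$ at $t=0$, and then $f=-\mathbf Bw$ is the solution. The derivative at this solution is the constant matrix
$\left(\begin{smallmatrix}\mathbf I&\mathbf B\\\mathbf A&\mathbf D\end{smallmatrix}\right)$,
whose determinant is $\det\mathbf T\neq0$. As in section~\ref{secconv}, there is a unique formal axis that solves the equations, and it converges. Theorem~\ref{main}, applied to the corresponding initial value, gives the existence, uniqueness and convergence of $G$.

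Let $N=G^{-1}(M)$ and let $F\colon M\to\tilde M$ be a formal equivalence. Then $\tilde M$ has an invertible twist matrix, so it has a convergent normalizing map $\tilde G$. The maps \eqref{lin} commute with $\Pi$. By Lemmas~\ref{linpart} and~\ref{nat}, $F_0(N)$ is therefore in complete normal form. The unipotent map $FGF_0^{-1}$ sends it to $\tilde M$, and so it equals $\tilde G$. Thus $F=\tilde GF_0G^{-1}$ converges, and $\tilde G^{-1}(\tilde M)=F_0(N)$. The converse is clear. \qed

\section{Convergence of formal equivalences}\label{secgen}

In this section $Q$ is any product quadric, so the annuli are no longer available. We use instead the failure of local deck transformations to commute. We first prove a general convergence criterion.

\subsection{A convergence criterion}
A {\it conical map} is a series $g=\sum_{m\geq1}g_m$ of rational maps of $\cc^n$, where $g_m$ is homogeneous of degree $m$. It {\it converges at} $x_0\neq0$ if $g_t(x)=\sum t^{m-1}g_m(x)$ is the expansion of a map holomorphic near $(0,x_0)$. Conical maps are composed as power series in $t$.

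\begin{prop}\label{rigid}
Let $\Phi=I+\sum_{m\geq2}\Phi_m$ be a formal power series map of $\cc^n$, with $\Phi_m$ homogeneous of degree $m$. For $1\leq i\leq2n$, let $g_i$ and $\tilde g_i$ be conical maps that converge at $x_0$ and satisfy $\Phi g_i=\tilde g_i\Phi$. Suppose that both have the form $I+Y_i+\cdots$, where all $Y_i$ have the same degree $k+1\geq2$ and the dots have higher degree. If $Y_1(x_0),\dots,Y_{2n}(x_0)$ form a basis of $\cc^n$ over $\rr$, then $\Phi$ converges.
\end{prop}
\begin{proof}
By homogeneity we may assume that $|x_0|<1$. Take a small closed ball $B$ about $x_0$, inside the unit ball, and a slightly larger open ball $U$ with $0\notin\ov U$. We may assume that $g_{i,t}^{\pm1}$ and $\tilde g_{i,t}^{\pm1}$ are holomorphic near $\{0\}\times\ov U$, and that the $Y_i(x)$ form a real basis for $x\in\ov U$. Let $\|\cdot\|$ be the sup norm on $B$, and set
\[
R_N=\min_{2\leq m\leq N}\|\Phi_m\|^{-1/(m-1)}.
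\]
Suppose that $\Phi$ diverges. Then $R_N\to0$ by \eqref{bern}.

\smallskip
{\it Step 1: there is $\e>0$ such that $R_N\geq\e N^{-1/k}$ for all $N$.}
Write $g_{i,t}=I+t^kv_i(t,\cdot)$ and $\tilde g_{i,t}=I+t^k\tilde v_i(t,\cdot)$. As $B$ is small, there are holomorphic functions $a_i(t,x)$ near $\{0\}\times B$ with $\sum a_iv_i=x$. The conjugacy equations and Euler's identity give
\begin{equation}\label{euler}
x+\sum_{m\geq2}mt^{m-1}\Phi_m=\sum_ia_i\,\tilde v_i(t,\Phi_t)-\sum_{m\geq2}t^{m-1}\cL E_m,
\end{equation}
where $\Phi_t(x)=t^{-1}\Phi(tx)$ and
\[
\cL E_m=t^{-k}\sum_ia_i\bigl\{\Phi_m(x+t^kv_i)-\Phi_m(x)-t^kD\Phi_m(x)v_i\bigr\}.
\]
By \eqref{bern}, $|\Phi_m(x+\zeta v_i)|\leq C\|\Phi_m\|$ for $x\in B$ and $|\zeta|\leq2/m$. Cauchy's inequality then gives $\|\cL E_m\|\leq Cm^2|t|^k\|\Phi_m\|$ when $t$ is small and $m|t|^k\leq1$.

Fix $N$, let $R\leq\e N^{-1/k}$, and use the submultiplicative seminorm $\|u\|_R=\sum_{q<N}\|u^{(q)}\|R^q$. Estimating on $|t|=2R$, we get $\|\cL E_m\|_R\leq m\|\Phi_m\|/2$ for $m\leq N$, if $\e$ is small. Let $\Sigma(R)=\sum_{m=2}^N\|\Phi_m\|R^{m-1}$. Expanding $\tilde v_i(t,x+u)$ in powers of $(t,u)$, we find constants $b\in(0,1)$ and $C_1$, independent of $N$ and of the small $\e$, such that the first sum on the right of \eqref{euler} has seminorm at most $C_1$ whenever $\Sigma(R)\leq b$. In that case \eqref{euler} gives
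\[
\sum_{m=2}^Nm\|\Phi_m\|R^{m-1}\leq2C_1.
\]
The terms with $m>8C_1/b$ then contribute at most $b/4$ to $\Sigma(R)$. So do the remaining terms if $\e$ is small, because $R\leq\e$. Thus $\Sigma(R)\leq b$ implies $\Sigma(R)\leq b/2$. By continuity in $R$ we obtain $\Sigma(\e N^{-1/k})\leq b$, which proves the assertion.

\smallskip
{\it Step 2: an approximate conjugacy.}
Let $K$ be a large integer, to be fixed in Step~4. There are arbitrarily large $N$ such that $N'=K^kN$ satisfies $R_{N'}\geq R_N/(2K)$. Otherwise we would have $R_{K^{kq}N}\leq(2K)^{-q}R_N$ for some $N$ and all $q$, contrary to Step~1. From now on $N\to\infty$ through such values, and $C_K$ denotes constants independent of $N$. Set
\[
R=R_N/(2K),\qquad P(y)=y+\sum_{m=2}^{N'}R^{m-1}\Phi_m(y),\qquad h_i=g_{i,R},\quad\tilde h_i=\tilde g_{i,R}.
\]
Each term of the sum has norm at most $1$, so by \eqref{bern} it is bounded by $(C|y|)^m$. For fixed $m$, it tends to $0$. Hence there is $c\in(0,1)$, independent of $K$ and $N$, such that $|P(y)-y|\leq o(1)|y|$ for $|y|\leq8c$.

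By homogeneity, for large $N$ the maps $h_i^{\pm1}$ and $\tilde h_i^{\pm1}$ are holomorphic on any given bounded part of a conical neighborhood of $\cc^*\ov U$. There they equal $I\pm R^kY_i+O(R^{k+1}|y|^{k+2})$. Let $h=h_i^{\pm1}$, and let $\tilde h$ be the corresponding map. On the disc $|y|\leq4c$ of a complex line through $0$ and a point of $U$, the map $Ph-\tilde hP$ is holomorphic and bounded by $1$. By the conjugacy equation, it vanishes to order $N'+1$ at $0$. The Schwarz lemma gives
\begin{equation}\label{err}
|Ph(y)-\tilde hP(y)|\leq2^{-N'},\qquad y\in\cc^*U,\quad|y|\leq2c.
\end{equation}

\smallskip
{\it Step 3: extension to sectors.}
Let $x\in B$ and $\omega^{4k}=1$. All estimates below are uniform in $x$. Choose {\it real} numbers $b_i$ such that $Y=\sum b_iY_i$ satisfies $Y(x)=-x/(k\omega^k)$. The flow of $Y$ preserves the line $\cc x$, where at time $\sigma$ it is given by
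\[
\zeta x\mapsto\zeta\bigl(1+\sigma(\zeta/\omega)^k\bigr)^{-1/k}x.
\]
Let $\Omega_\omega=\{c/2\leq|\zeta|\leq8K,\ |\arg(\zeta/\omega)|\leq7\pi/(8k)\}$. Since $\sin(\pi/8)>1/3$, we have
\[
|1+\sigma(\zeta/\omega)^k|\geq\tfrac13\max(1,\sigma|\zeta|^k),\qquad\zeta\in\Omega_\omega,\quad\sigma\geq0.
\]
So the trajectory of $\zeta x$ stays in $|y|\leq3|\zeta|$, and at time $\sigma_0=3c^{-k}$ it lies in $|y|\leq c$. Up to that time it stays in a compact subset of $\cc^*B$ that depends only on $K$.

Consider the word
\[
\mathsf h=\bigl(h_1^{\lfloor b_1R^{-k/2}\rfloor}\cdots h_{2n}^{\lfloor b_{2n}R^{-k/2}\rfloor}\bigr)^{\lfloor\sigma_0R^{-k/2}\rfloor}.
\]
It has $O(R^{-k})$ letters, and $R^{-k}\leq C_KN$ by Step~1. Let $\mathsf h_l$ be the composition of the first $l$ letters to be applied, and define $\tilde{\mathsf h}$ and $\tilde{\mathsf h}_l$ in the same way. For both words, the block in parentheses equals $I+R^{k/2}Y+o(R^{k/2})$ on compact subsets of $\cc^*U$, so it is a step of Euler's method for $Y$. Each letter has derivative $I+O(R^k)$ there. By the discrete Gronwall inequality, $\mathsf h_l$ and $\tilde{\mathsf h}_l$ follow the flow of $Y$ with error $o(1)$ near the above trajectories, and so do their inverses. In particular, $\tilde{\mathsf h}_l^{-1}$ is defined and $C_K$-Lipschitz on the ball of radius $1/C_K$ about $\mathsf h_l(\zeta x)$. Therefore
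\[
F_\omega(\zeta)=\tilde{\mathsf h}^{-1}P\,\mathsf h(\zeta x)
\]
is holomorphic on $\Omega_\omega$ and equals $\zeta x+o(1)$ there.

If $|\zeta|=c/2$, then \eqref{err} applies at all the points $\mathsf h_l(\zeta x)$. Summing the differences of consecutive terms of the sequence $\tilde{\mathsf h}_l^{-1}P\,\mathsf h_l(\zeta x)$, we get, for large $N$,
\begin{equation}\label{inner}
|F_\omega(\zeta)-P(\zeta x)|\leq C_KN2^{-N'}\leq\tfrac12\,2^{-N'/2},\qquad\zeta\in\Omega_\omega,\quad|\zeta|=c/2.
\end{equation}

\smallskip
{\it Step 4: the contradiction.}
Let $\omega,\omega'$ be consecutive roots of unity, and measure the angle $\vartheta$ from their bisector. Then $\Omega_\omega\cap\Omega_{\omega'}$ contains the region $c/2\leq|\zeta|\leq8K$, $|\vartheta|\leq5\pi/(8k)$. On it $|F_\omega-F_{\omega'}|\leq1$, and on its inner arc $|F_\omega-F_{\omega'}|\leq2^{-N'/2}$. Let $\kappa=4k/5$. The harmonic function
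\[
\Bigl(\frac{c}{16K}\Bigr)^\kappa\Bigl\{\Bigl(\frac{8K}{|\zeta|}\Bigr)^\kappa-\Bigl(\frac{|\zeta|}{8K}\Bigr)^\kappa\Bigr\}\cos\kappa\vartheta
\]
is at most $1$ on the inner arc and vanishes on the rest of the boundary. It is at least $(c/16K)^\kappa$ on the segment $\vartheta=0$, $c/2\leq|\zeta|\leq4K$. The maximum principle for $\log|F_\omega-F_{\omega'}|$ gives, on this segment,
\begin{equation}\label{radial}
|F_\omega-F_{\omega'}|\leq2^{-c'K^{k/5}N},\qquad c'=\tfrac12(c/16)^\kappa.
\end{equation}
Since $c$ does not depend on $K$, we can fix $K$ so that $2^{-c'K^{k/5}}\leq c/(8K)$. The bounds in \eqref{inner} and \eqref{radial} are then at most $(c/8K)^N$.

For $2\leq m\leq N$ we have
\[
R^{m-1}\Phi_m(x)=\frac1{2\pi i}\int_{|\zeta|=c/2}P(\zeta x)\,\zeta^{-m-1}\,d\zeta.
\]
Cut the circle at the $4k$ bisectors. On each arc, replace $P(\zeta x)$ by the corresponding $F_\omega$, and push the arc to $|\zeta|=4K$. The radial segments carry only the differences \eqref{radial}. Hence
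\[
R^{m-1}\|\Phi_m\|\leq C_K\bigl\{(4K)^{-m}+(c/8K)^N(2/c)^m\bigr\}\leq2C_K(4K)^{-m}.
\]
Take $m$ at which the minimum defining $R_N$ is attained. The left-hand side is then $(2K)^{1-m}$, so $m$ stays bounded as $N\to\infty$. This contradicts $R_N\to0$.
\end{proof}

\subsection{Local deck transformations}
Off the mirrors, the conditions $\pi_{i,t}\tau_{ij,t}=\pi_{i,t}$ and $\tau_{ij,0}=T_{ij}$ define a unique conical map $\tau_{ij}$. It is an involution, and it converges at every point off the mirrors when $M$ is analytic. So all words in the $\tau_{ij}$ converge at each point outside a countable union of hyperplanes that depends only on $Q$.

A word whose linear part is the identity has the form $I+Y+\cdots$, where $Y$ has degree $2$ and depends $\rr$-linearly on the cubic terms of $E$. Let $\cL V$ be the real span of these vector fields $Y$. Conjugating by the $\tau_{ij}$ shows that $\cL V$ is invariant under all $T_{ij}$. An iterated commutator of $k$ such words has the form $I+Y'+\cdots$, where $Y'$ has degree $k+1$ and is, up to sign, the corresponding Lie bracket of length $k$.

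\begin{lemma}\label{span}
Let $p\geq2$. There are $M$ and $k\in\{1,5\}$ such that the brackets of length $k$ of elements of $\cL V$ span $\cc^{2p}$ over $\rr$ at all points of an open dense set.
\end{lemma}
\begin{proof}
Let $\cL U$ be the complex span of the fields $\ell(x_h)\,Bx_j$ with $h\neq j$. Here $\ell$ is a linear form, and $B$ is a traceless $2\times2$ matrix, regarded as a linear field on the $x_j$-plane. The space $\cL U$ is preserved by $A\mapsto\rho A\rho$. So the $A\in\cL U$ with $\rho A\rho=-A$ form a real form of $\cL U$, which is Zariski dense. For such an $A$, let $\Theta=I+A/2$ and $M=\pi_1^0\Theta(\fix\rho)$. After a change of $x$ tangent to the identity, which does not affect $\cL V$, we have $\pi_1=\pi_1^0\Theta$ and $\pi_2=\pi_2^0\rho\Theta\rho$. Hence, for $h\neq j$, the quadratic term of $(\tau_{1h}\tau_{2j})^2$ is, up to sign,
\begin{equation}\label{Y}
Y=(1-T_{1h}^*)(1-T_{2j}^*)A=l_h\,Bx_j+n_j\,B'x_h,
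\end{equation}
where $B$ is odd under $T_{2j}$ and $B'$ is odd under $T_{1h}$. With $H=\xi\pd_\xi-\eta\pd_\eta$, we can write
\[
B=\alpha H+\beta(\xi\pd_\eta-\mu_j^2\eta\pd_\xi),\qquad B'=\alpha'H+\beta'(\xi\pd_\eta-\eta\pd_\xi).
\]
Exchanging $h$ and $j$ gives a field in $\cL V$ whose $x_j$-component is $n_hB^*x_j$, where $B^*$ is odd under $T_{1j}$. The $(-1)$-eigenlines of $T_{1h}$ and $T_{2h}$ are distinct. So $B$ and $B^*$ take all odd values independently as $A$ ranges over $\cL U$. We may therefore choose $A$ so that, for all pairs $(h,j)$, the numbers $\alpha,\beta,\alpha',\beta'$ are non-zero and the matrices $B$, $B^*$ and $C=[B,B^*]$ are invertible. The last condition is not void, as $B=H$, $B^*=\xi\pd_\eta-\eta\pd_\xi$ shows. All our fields are polynomial, so a real rank attained at one point is attained on an open dense set.

{\it Case 1: $\mu_h^3\neq1$ for some $h$.} Let $j\neq h$. The two summands of \eqref{Y} lie in the sums of eigenspaces of $S_h^*$ for the eigenvalues $\mu_h^{\pm1}$ and for $1,\mu_h^{\pm2}$, respectively. These two sets remain disjoint when their complex conjugates are added. So a real polynomial in $S_h^*$ separates the summands, and each of them belongs to $\cL V$. The same holds with $h$ and $j$ exchanged in \eqref{Y}. Thus, for every index $j$, there is an index $h\neq j$ such that $\cL V$ contains $l_hBx_j$ and $n_hB^*x_j$.

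We have $B^2=b\mathbf I$ and $(B^*)^2=b^*\mathbf I$ with $bb^*\neq0$, and $C$ anticommutes with $B$ and $B^*$. So, up to non-zero real factors, the brackets of length $5$ include
\[
b\,l_h^4n_h\,BCx_j,\quad b^*l_h^2n_h^3\,BCx_j,\quad b\,l_h^3n_h^2\,B^*Cx_j,\quad b^*l_hn_h^4\,B^*Cx_j.
\]
At a generic point, $bl_h^2/(b^*n_h^2)$ is not real. Also $BCx_j$ and $B^*Cx_j$ are independent over $\cc$, since $B^{-1}B^*$ is not scalar. So these four fields span the $x_j$-plane over $\rr$, and we take $k=5$.

{\it Case 2: $\mu_h^3=1$ for all $h$.} Fix $h\neq j$. Averaging $Y$ over the powers of $S_j$ gives $\alpha l_hHx_j\in\cL V$. At a generic point, this field and its pull-back by $S_h$ span $\cc Hx_j$ over $\rr$. In the same way we obtain $\cc Hx_h$. These two lines span the common kernel of $d(\xi_j\eta_j)$ and $d(\xi_h\eta_h)$ in the $(x_j,x_h)$-space. It remains to show that the vector
\[
\bigl(Y(\xi_j\eta_j),\,Y(\xi_h\eta_h)\bigr)=\bigl(\beta\,l_h\,(\xi_j^2-\mu_j^2\eta_j^2),\ \beta'n_j\,(\xi_h^2-\eta_h^2)\bigr)
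\]
and its compositions with powers of $S_j$ and $S_h$ span $\cc^2$ over $\rr$ at one point. Take $x_h=(1,-1)$ and a generic $x_j$. Then $Y$ and $S_j^*Y$ give $\cc\times0$, while $Y'=S_h^*Y-(S_h^{-1})^*Y$ and $S_j^*Y'$ give $0\times\cc$. So we take $k=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{generic}}
By Lemma~\ref{span}, we can choose a point $x_0$ at which all words converge, and iterated commutators $g_1,\dots,g_{4p}$ of length $k$, such that for one $M$ their terms of degree $k+1$ form a real basis at $x_0$. For an arbitrary $M$, let $\Delta$ be the real determinant of the corresponding $4p$ vectors. It is a non-zero polynomial in the real and imaginary parts of the cubic coefficients.

Suppose that $\Delta\neq0$ and that $F$ sends $M$ onto a real analytic $\tilde M$. Composing $F$ with the inverse of its Taylor polynomial of degree $2$, we may assume that $F$ is unipotent and that $\tilde M$ is a third order perturbation of $Q$. The maps $\Phi\tau_{ij}$ and $\tilde\tau_{ij}\Phi$ have the same linear part and the same composition with $\tilde\pi_i$, so they are equal. Hence $\Phi g_i=\tilde g_i\Phi$, where $\tilde g_i$ is the same word in the $\tilde\tau_{ij}$. Since $\Phi$ is tangent to the identity, $g_i$ and $\tilde g_i$ agree through degree $k+1$. By Proposition~\ref{rigid}, $\Phi$ converges. Then $F\pi_1=\tilde\pi_1\Phi$ converges, and so does $F$ by Lemma~\ref{test}. \qed

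\section{Divergence at an elliptic CR singularity}\label{secdiv}

In this section we prove Theorem~\ref{div}. We encode a vector field of the $w$-space in a real submanifold, and we recover it as a bracket of the fields $X_j$. Here all $\mu_j>1$, and $\rho$ sends $x_j$ to $-(\mu_j^{1/2}\ov\eta_j,\ \mu_j^{-1/2}\ov\xi_j)$. In particular, $(\xi\eta)\circ\rho=\ov{\xi\eta}$.

\subsection{Two formally equivalent submanifolds}
Let $u=w_1w_2$. For $\iota=0,1$ set
\[
D^\iota=(1-\iota uw_1)\,w_1\pd_{w_1}+(-1+u+\iota uw_1)\,w_2\pd_{w_2},\qquad L^\iota=uD^\iota.
\]
Then $D^\iota u=u^2$ and $D^\iota(1/w_1)=-1/w_1+\iota u$. The divergent Euler series $\phi(u)=\sum_{n\geq0}(-1)^nn!\,u^{n+1}$ satisfies $u^2\phi'+\phi=u$. The real formal map
\[
h(w)=\Bigl(\frac{w_1}{1-w_1\phi(u)},\ w_2(1-w_1\phi(u)),\ w_3,\dots,w_p\Bigr)
\]
preserves $u$ and replaces $1/w_1$ by $1/w_1-\phi(u)$. Hence $h_*L^1=L^0$.

Put $e_j=\xi_j/\eta_j$. We lift $L^\iota$ by $w=\xi\eta$ to the holomorphic field in $x$ that annihilates all $e_j$, and we keep the same name for the lift. Since $ue_1/e_2=\xi_1^2\eta_2^2$, the field $(e_1/e_2)L^\iota$ is holomorphic and vanishes to order $5$ at $0$. Let $\Theta^\iota$ be its time-one map, and let
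\[
M^\iota=\pi_1^0\Theta^\iota(\fix\rho).
\]
This is a real analytic third order perturbation of $Q$, with projections $\pi_1^0\Theta^\iota$ and $\pi_2^0\rho\Theta^\iota\rho$. In particular, it satisfies condition D.

Write $h(w)=\beta(w)^2w$ with $\beta_j(0)=1$. The map $\hat h\colon x_j\mapsto\beta_j(\xi\eta)x_j$ commutes with $\rho$ and preserves each $e_j$. It satisfies $\hat h\Theta^1=\Theta^0\hat h$ and $\pi_1^0\hat h=\Lambda_\beta\pi_1^0$. Therefore $\Lambda_\beta$ is a formal equivalence from $M^1$ to $M^0$.

\subsection{Their annuli}
We drop the index $\iota$ and use $\Theta(x)$ as coordinates on $\cL M$. Then $\pi_1=\pi_1^0$. The maps $\Theta$ and $\rho\Theta\rho$ are the flows of $L$ for the times $e_1/e_2$ and $\mu_1e_2/(\mu_2e_1)$. So $\pi_2=\pi_2^0\circ\exp(-\kappa L)$, where $\kappa=e_1/e_2-\mu_1e_2/(\mu_2e_1)$. Set $\psi_j=0$ for $j>2$, and
\[
\psi_1=\frac{e_1+e_1^{-1}}{\mu_1^2-1}\Bigl(\frac{\mu_1^2}{e_2}+\frac{\mu_1e_2}{\mu_2}\Bigr),\qquad
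\psi_2=-\frac{e_2+e_2^{-1}}{\mu_2^2-1}\Bigl(e_1+\frac{\mu_1\mu_2}{e_1}\Bigr).
\]
Write $x_j=(r_js_j,r_j/s_j)$, so that $e_j=s_j^2$. A direct computation shows that $\psi_j$ is invariant under $s_j\mapsto1/s_j$, and that $\psi_j-\kappa$ is invariant under $s_j\mapsto\mu_j/s_j$. Let $L_t$ be the pull-back of $L$ by $x\mapsto tx$. It is a field in the variables $r$ only. The curves
\[
s_j=s,\qquad s_k=\text{const}\quad(k\neq j),\qquad r=\exp(\psi_jL_t)(r^0)
\]
therefore solve \eqref{ann} with $m=\mu_j$. By Lemma~\ref{annuli}, they are the annuli. So the $s_j$ are the invariants of section~\ref{secann}, and
\begin{equation}\label{exinv}
c_j^2=z_j^2/w_j,\qquad X_j=\pd_{s_j}+(\pd_{s_j}\psi_j)L_t,\qquad[X_1,X_2]=\chi(s)L_t,
\end{equation}
where $\chi=\pd_{s_1}\pd_{s_2}(\psi_2-\psi_1)$. We have $\chi\not\equiv0$, because $\psi_1-\psi_2$ is a combination of the $e_1^{\pm1}e_2^{\pm1}$ with positive coefficients. The brackets $[X_j,X_k]$ with $\{j,k\}\neq\{1,2\}$ vanish.

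\subsection{Proof of Theorem~\ref{div}}
Suppose that $F\colon M^1\to M^0$ is a holomorphic equivalence. By Lemma~\ref{nat} and \eqref{exinv}, its permutation $\nu$ preserves $\{1,2\}$, and $(F'_{\nu(j)})^2w_j=z_j^2F''_{\nu(j)}$. Hence $F'_{\nu(j)}$ and $F''_{\nu(j)}$ are $z_j$ and $w_j$ times units. Moreover, $\hat F_t$ carries $L^1_t$ to $L_t^0$ times a rational function of $s$. For small $t\neq0$, both fields are holomorphic and non-zero near a given point of $\cL K$, so this function has a finite non-zero value $c$ at $s=(i,\dots,i)$, that is, on $z=0$. Therefore $F$ restricts to a biholomorphism $f$ of the $(w_1,w_2)$-plane that preserves the pair of axes and satisfies $f_*L^1=cL^0$.

In this plane, the formal map $A=f\circ h^{-1}$ satisfies $A_*L^0=cL^0$. Its components are $w_1e^{\alpha_1}$ and $w_2e^{\alpha_2}$, in some order. Let $\alpha=\alpha_1+\alpha_2$ and $H=w_1\pd_{w_1}-w_2\pd_{w_2}$, so that $D^0=H+uw_2\pd_{w_2}$. From $L^0u=u^3$ we get $L^0(ue^\alpha)=c(ue^\alpha)^3$, that is,
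\[
H\alpha=u\,(ce^{2\alpha}-1-w_2\pd_{w_2}\alpha).
\]
Suppose that $\alpha$ contains a monomial that is not a power of $u$, and take one of lowest degree. It survives on the left-hand side, while all such monomials on the right-hand side have higher degree. Hence $\alpha$ is a series in $u$. Since $D^0\log w_1$ and $D^0\log w_2$ are functions of $u$, the relation $A_*L^0=cL^0$ now shows that $D^0\alpha_1$ is a series in $u$. By the same argument, so is $\alpha_1$.

One component of $f=A\circ h$ is therefore
\[
\frac{w_1e^{\alpha_1(u)}}{1-w_1\phi(u)}=\sum_{n\geq1}e^{\alpha_1(u)}\phi(u)^{n-1}w_1^n.
\]
The terms for different $n$ involve different monomials in $(w_1,w_2)$. Since $f$ converges, both $e^{\alpha_1}$ and $e^{\alpha_1}\phi$ converge. This contradicts the divergence of $\phi$. \qed

\end{document}
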